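# The exact normalisability threshold of the $\Phi^3_3$ measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $\Phi^3_3$ measure on a three-dimensional torus, tamed by the cube of the Wick-ordered mass, is known to exist at small coupling and not to exist at large coupling. We show that the transition is sharp, and compute the critical curve from the optimal constant of a Gagliardo–Nirenberg inequality. On the curve itself the answer depends on the torus: the measure exists for side $2\pi$ and does not exist for side $1$. The proof slices the configurations according to the principal eigenvalue of the Anderson Hamiltonian whose potential is the field itself. The same method gives the critical curve of the focusing Hartree measure with Yukawa interaction.

**Contents.** 1 Introduction. 2 Proofs of the main theorems. 3 The variational formula and the removal of the cutoff. 4 The Hartree interaction. A Moment bounds. B Proof of Proposition 2.2.

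## 1 Introduction

Let $\mu$ be the Gaussian free field of mass one on $\mathbb T=(\mathbb R/\ell\mathbb Z)^3$. We study the $\Phi^3_3$ measure, formally proportional to
$$
\exp\Big(\frac\sigma3\int_{\mathbb T}:\!u^3\!:\;-\;A\Big|\int_{\mathbb T}:\!u^2\!:\Big|^\gamma\Big)\,d\mu(u),\qquad \sigma\ne0,\ A>0,\ \gamma\ge3 .
$$
The cubic term has no sign, and the question is whether the second term makes the total mass finite.

Questions of this kind go back to Lebowitz, Rose and Speer [LRS88] and Bourgain [Bou94], who treated focusing Gibbs measures on the circle. There the exact threshold in the critical case, endpoint included, was obtained by Oh, Sosoe and Tolomeo [OST22]. Taming by a power of the mass was studied in [CFL16]. In dimension $2$, the quartic measure does not exist [BS96], and a sharp transition for the cubic one is proved in [BSS25].

In dimension $3$ the best result is due to Oh, Okamoto and Tolomeo [OOT25]. They found $0<\sigma_0\le\sigma_1$ such that the measure exists if $|\sigma|<\sigma_0$, $\gamma=3$ and $A$ is large, and does not exist if $|\sigma|>\sigma_1$. They proved a similar statement for the critical Hartree interaction [OOT24], which lies just beyond the range of Bourgain's construction [Bou97]. These theorems leave the intermediate couplings undecided. To our knowledge, neither the sharpness of these two transitions nor their location was known.

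We first define the truncated measure. Let $E_N$ be the space of real trigonometric polynomials with frequencies $k\in\frac{2\pi}\ell\mathbb Z^3$, $|k|_\infty\le N$, and let $\pi_N$ be the orthogonal projection on $E_N$. For $m\ge1$ put
$$\|f\|_{(m)}^2=\|\nabla f\|_2^2+m^2\|f\|_2^2 .$$
Let $\mu_{N,m}$ be the standard Gaussian measure of $(E_N,\|\cdot\|_{(m)})$, with covariance function $G_m$, and let $c_m=G_m(0)$. Both depend on $N$. Set
$$
X(u)=\int(u^2-c_1),\qquad T(u)=\int(u^3-3c_1u),\qquad \alpha_{N,m}=\frac{\sigma^2\ell^3}3\int G_m^3 .
$$
Writing $\mu_N=\mu_{N,1}$ and $\alpha_N=\alpha_{N,1}$, define the probability measure
$$
d\rho_N=\mathcal Z_N^{-1}\exp\Big(\frac\sigma3T-\alpha_N-A|X|^\gamma\Big)d\mu_N .
$$
Integrals are taken against Lebesgue measure. For the normalised measure, replace $\sigma$ by $\ell^{3/2}\sigma$.

Let $Q$ be the positive radial decaying solution of $-\Delta Q+Q=Q^2$ on $\mathbb R^3$. It is unique, decays exponentially together with its gradient, satisfies $\|\nabla Q\|_2^2=\|Q\|_2^2=\frac12\int Q^3$, and optimises the Gagliardo–Nirenberg inequality [Wei83, Kwo89]
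$$
\|f\|_3^6\le\frac4{\|Q\|_2^2}\,\|\nabla f\|_2^3\,\|f\|_2^3,\qquad f\in H^1(\mathbb R^3). \tag{1.1}
$$
Our results involve two numbers:
$$
D=\frac{\|Q\|_2^2}{\sigma^2}-\frac{\ell^3}{4\pi},\qquad
x_0=\frac{\ell^3}{4\pi}\Big(1-\sum_{j\in\mathbb Z^3\setminus\{0\}}\frac{e^{-\ell|j|}}{\ell|j|}\Big).
$$
The sum decreases strictly in $\ell$, so $x_0$ has the sign of $\ell-\ell_*$ for a unique $\ell_*$. The six shortest vectors show that $\ell_*>1$, and the bound $|j|\ge|j|_1/\sqrt3$ shows that $\ell_*<2\pi$.

Let $\mathcal C^a$ be the closure of the smooth functions in $B^a_{\infty,\infty}(\mathbb T)$. We distinguish two behaviours as $N\to\infty$.

* *Normalisability:* $\mathcal Z_N$ converges in $(0,\infty)$, and $\rho_N$ converges weakly in $\mathcal C^{-s}$ for every $s>1/2$.
* *Collapse:* $\mathcal Z_N\to\infty$, and $\rho_N(\|u\|_{\mathcal C^{-s}}\le r)\to0$ for every $r>0$ and $s<1$.

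**Theorem 1.**

1. *If $D\le0$, collapse occurs for all $A>0$ and $\gamma\ge3$.*
2. *If $D>0$ and $\gamma>3$, normalisability holds for all $A>0$.*
3. *Let $D>0$ and $\gamma=3$. Normalisability holds if $6AD^2>1$, and collapse occurs if $6AD^2<1$. If $6AD^2=1$, normalisability holds for $\ell>\ell_*$ and collapse occurs for $\ell<\ell_*$.*

The two thresholds of [OOT25] can therefore be taken equal, with common value $\sigma_*=\sqrt{4\pi}\,\ell^{-3/2}\|Q\|_2$. On their torus, $\ell=2\pi$, all cases are decided. For $\gamma=3$, the measure exists if and only if
$$
|\sigma|<\sigma_*\qquad\text{and}\qquad A\ge\frac16\Big(\frac{\|Q\|_2^2}{\sigma^2}-2\pi^2\Big)^{-2}.
$$

Our method comes from the work of Hsu and Labbé [HL23] on the Anderson Hamiltonian with white noise, which follows Chouk and van Zuijlen [CvZ21]. There, rescaling turns a very low principal eigenvalue into a large deviation of a small noise. A partition of unity localises this event, and a Gagliardo–Nirenberg inequality gives its exact cost. We apply this idea to the Anderson Hamiltonian $-\Delta-\sigma u$. Set
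$$
\lambda(u)=-\inf\operatorname{spec}(-\Delta-\sigma u)=\sup_{f\in H^1(\mathbb T),\,\|f\|_2=1}\Big(\sigma\int uf^2-\|\nabla f\|_2^2\Big).
$$
For $x\ge0$ and $m^2\in\{1,2,\dots\}$, consider the slice
$$
\mathcal S(m,x)=\{u\in E_N:\ X(u)\le x,\ \ m^2-1<\lambda(u)\le m^2\},
$$
where the lower bound on $\lambda$ is dropped if $m=1$. The heart of the proof is a tail estimate for $\lambda$ in the presence of the interaction.

**Theorem 2.** *Fix $\sigma\neq0$ and $s\in(1/2,2/3)$. There is $C$ such that, for all $N$, $m$ and $x$,*
$$
\int_{\mathcal S(m,x)}\exp\Big(\frac\sigma3T-\alpha_N+\|u\|_{\mathcal C^{-s}}\Big)d\mu_N\le\exp\big(\Psi(m,x)+C(m+x)^{5/3}\big),
$$
*where*
$$\Psi(m,x)=\frac{m^2}2(x-x_0)-\frac D3m^3 .$$

Here is how to read $\Psi$. Under $\mu_{N,m}$, the field $\sigma m^{-2}u(\cdot/m)$ is a free field of intensity $|\sigma|m^{-3/2}$ on a torus of side $m\ell$. In this small-noise picture, $\lambda\approx m^2$ is produced by the soliton $\sigma^{-1}m^2Q(m\,\cdot)$, at a net cost $\|Q\|_2^2m^3/(3\sigma^2)$. The remaining terms come from changing the mass of the free field from $1$ to $m$, which lowers $X$ and makes room for the soliton. That a negative Wick-ordered mass can hide a soliton was discovered in [OOT24, OOT25].

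The eigenvalue is used in both directions. The bound $\lambda\le m^2$ makes the energy coercive, as on a Nehari manifold, while $\lambda>m^2-1$ forces the cost of a soliton. No smallness of $\sigma$ is needed.

For the Hartree interaction, write $\|h\|_{H^{-1}}^2=\int h\,(1-\Delta)^{-1}h$ and, for $\sigma>0$,
$$
a_{N,m}=\int\|u^2-c_m\|_{H^{-1}}^2\,d\mu_{N,m},\qquad
\widetilde{\mathcal Z}_N=\int\exp\Big(\frac\sigma4\big(\|u^2-c_1\|_{H^{-1}}^2-a_{N,1}\big)-A|X|^3\Big)d\mu_N .
$$
Let $R$ be the ground state of $-\Delta R+R=(\frac1{4\pi|\cdot|}*R^2)R$ on $\mathbb R^3$, and put $\widetilde D=\|R\|_2^2/\sigma-\ell^3/(4\pi)$.

**Theorem 3.** *If $\widetilde D>0$ and $6A\widetilde D^2>1$, then $\sup_N\widetilde{\mathcal Z}_N<\infty$. If $\widetilde D\le0$ or $6A\widetilde D^2<1$, then $\widetilde{\mathcal Z}_N\to\infty$.*

Two boundary cases are not decided here. One is the critical curve in Theorem 3. The other is the critical curve in Theorem 1 for the single side length $\ell_*$. In that case the proof discards a favourable term $-x/2$, which is smaller than our error but should exceed the true one. This suggests the following.

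**Conjecture 1.1.** *Normalisability holds when $\ell=\ell_*$, $\gamma=3$, $D>0$ and $6AD^2=1$.*

Section 2 states the ingredients and proves Theorems 1 and 2. The two ingredients that rest on stochastic control are proved in Section 3, and Section 4 proves Theorem 3. Routine estimates are gathered in the appendices.

## 2 Proofs of the main theorems

Fix $s\in(1/2,2/3)$ and write $\|\cdot\|_{-s}$ for the norm of $\mathcal C^{-s}$. Constants $C$ may depend on $\ell,\sigma,A,\gamma,s$, but never on $N$, $m$ or $x$.

### 2.1 Simple properties of the free field and of the torus

Sums over $k$ and $q$ run over $\frac{2\pi}\ell\mathbb Z^3$. Put $\langle k\rangle_m=(m^2+|k|^2)^{1/2}$. Comparison with integrals gives, for $m\ge1$ and $a>3$,
$$
\sum_k\langle k\rangle_m^{-a}\le C_am^{3-a},\qquad \sum_q\langle k-q\rangle_1^{-2}\langle q\rangle_m^{-2}\le C\langle k\rangle_m^{-1}. \tag{2.1}
$$
(The second integral equals $2\pi^2|k|^{-1}\arctan\frac{|k|}{m+1}$.)

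**Lemma 2.1** (Change of mass). *Let $d_N(m)=\ell^3(c_1-c_m)$ and $\Lambda_N(m)=\int_1^md_N(r)\,r\,dr$. Then*
$$
d\mu_N=\exp\Big(\frac{m^2-1}2X+\Lambda_N(m)\Big)d\mu_{N,m}. \tag{2.2}
$$
*As $N\to\infty$, the non-negative quantities $d_N(m)$ and $\Lambda_N(m)$ increase to limits satisfying*
$$
d(m)=\frac{\ell^3m}{4\pi}-x_0+O(e^{-\ell m}),\qquad \Lambda(m)=\frac{\ell^3m^3}{12\pi}-\frac{x_0m^2}2+O(1). \tag{2.3}
$$
*Moreover, $\alpha_N-\alpha_{N,m}$ and $a_{N,1}-a_{N,m}$ lie in $[0,C\log m]$.*

*Proof.* Identity (2.2) holds with $\log\int e^{-(m^2-1)X/2}d\mu_N$ in place of $\Lambda_N(m)$. This function vanishes at $m=1$, and its derivative is $-m\int X\,d\mu_{N,m}=m\,d_N(m)$.

Next, $d_N(m)=\sum_{|k|_\infty\le N}(\langle k\rangle_1^{-2}-\langle k\rangle_m^{-2})$ has non-negative terms. By Poisson summation its limit is
$$
\frac{\ell^3}{4\pi}\Big(m-1+\sum_{j\ne0}\frac{e^{-\ell|j|}-e^{-m\ell|j|}}{\ell|j|}\Big),
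$$
which gives (2.3).

Finally, $\alpha_{N,m}$ and $a_{N,m}$ are positive multiples of truncated sums over $k_1+k_2+k_3=0$. The summands are $\prod_i\langle k_i\rangle_m^{-2}$ and $\langle k_1\rangle_m^{-2}\langle k_2\rangle_m^{-2}\langle k_3\rangle_1^{-2}$ respectively. Both sums decrease in $m$, and by (2.1) their derivatives are bounded by $Cm\sum_k\langle k\rangle_m^{-5}\le C/m$. ∎

**Proposition 2.2** (See Appendix B). *For $m\ge1$ and $f\in H^1(\mathbb T)$,*
$$
\|f\|_3^3\le\frac{1+Cm^{-2}}{(2\|Q\|_2^2m^3)^{1/2}}\,\|f\|_{(m)}^3,\qquad
\|f^2\|_{H^{-1}}^2\le\frac{3(1+Cm^{-1})}{4\|R\|_2^2m^3}\,\|f\|_{(m)}^4 .
$$

We also use the standard product estimate [BCD11, Ch. 2]. For $0<a<b$,
$$
\Big|\int hfg\Big|\le C\|h\|_{\mathcal C^{-a}}\big(\|f\|_{H^b}\|g\|_2+\|f\|_2\|g\|_{H^b}\big). \tag{2.4}
$$
Taking $a=s$ and $b=2/3$, and interpolating, we obtain
$$
\Big|\int hf^2\Big|\le C\|h\|_{-s}\,\|f\|_2^{4/3}\|f\|_{(m)}^{2/3}\le Cm^{-4/3}\|h\|_{-s}\,\|f\|_{(m)}^2 . \tag{2.5}
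$$

### 2.2 A variational formula

Fix $N$ and $m$. Let $(Y_t)_{t\le1}$ be a standard Brownian motion in $(E_N,\|\cdot\|_{(m)})$, so that $Y=Y_1$ has law $\mu_{N,m}$. Define
$$
\mathbb Y_t=Y_t^2-tc_m,\qquad \dot Z_t=\pi_N(m^2-\Delta)^{-1}\mathbb Y_t,\qquad Z=\int_0^1\dot Z_t\,dt,\qquad W=Y+\sigma Z,
$$
$$
\Xi=2\sigma YZ+\sigma^2Z^2,\qquad p_0=\int\Big(\sigma^2YZ^2+\frac{\sigma^3}3Z^3\Big),\qquad q_0=\int(W^2-c_m).
$$

**Lemma 2.3** (See Appendix A). *The random variable*
$$
\mathcal M=1+\|W\|_{-s}+\|\Xi\|_{-s}+|p_0|+m^{1/2}|q_0|+m^{1/2}\|(m^2-\Delta)^{-1/2}W\|_2
$$
*has moments of all orders, bounded uniformly in $N$ and $m$. For deterministic $\varphi$ and $p<\infty$, the $L^p$ norm of $\int W\varphi$ is at most $C_p\|\varphi\|_2/m$. The same bounds hold with $Z$ replaced by $0$.*

*Suppose that $m=1$ and that the Brownian motions for different $N$ are projections of one process. Then $(W,\Xi,p_0,q_0)$ converges as $N\to\infty$, in every $L^p$, with values in $\mathcal C^{-s}\times\mathcal C^{-s}\times\mathbb R^2$.*

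A *control* is a progressively measurable $E_N$-valued process $w$, on any filtered space on which $(Y_t)$ is a Brownian motion. We require that $\mathbb E\int_0^1\|w_t\|_{(m)}^2dt<\infty$ and that $\Upsilon=\int_0^1w_t\,dt$ has finite moments of all orders. Given a control, put
$$
u=W+\Upsilon,\qquad I(\Upsilon)=p_0+\int\Xi\Upsilon+\int W\Upsilon^2+\frac13\int\Upsilon^3 .
$$
Note that
$$
X(u)=q_0+2\int W\Upsilon+\|\Upsilon\|_2^2-d_N(m). \tag{2.6}
$$

**Proposition 2.4** (See Section 3). *Let $g:E_N\to[-\infty,\infty)$ be measurable and not almost everywhere $-\infty$. Assume that $\frac\sigma3T+g$ is bounded above. Then*
$$
\log\int e^{\frac\sigma3T-\alpha_{N,m}+g}d\mu_{N,m}=\max_w\mathbb E\Big[g(u)+\sigma I(\Upsilon)-\sigma(c_1-c_m)\int u-\frac12\int_0^1\|w_t\|_{(m)}^2dt\Big].
$$

The next statement holds for every coupling. It is used only to pass from uniform bounds to convergence.

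**Proposition 2.5** (See Section 3). *If $\delta>0$ and $g:\mathcal C^{-s}\times\mathbb R\to\mathbb R$ is bounded and Lipschitz, then*
$$
L_N=\log\int\exp\Big(\frac\sigma3T-\alpha_N+g(u,X)-\delta\|u\|_{-s}^8\Big)d\mu_N
$$
*converges in $\mathbb R$.*

### 2.3 The tail estimate

Let $\mathcal E_m>0$ be defined by $\mathcal E_m^2=2\|Q\|_2^2m^3/\sigma^2$. This is the squared $\|\cdot\|_{(m)}$ norm of the soliton on $\mathbb R^3$. By (2.3),
$$
\frac{m^2}2x+\Lambda(m)-\frac{\mathcal E_m^2}6=\Psi(m,x)+O(1). \tag{2.7}
$$

*Proof of Theorem 2.* Write $\mathcal S=\mathcal S(m,x)$ and $n=m+x$. We may assume that $\mathcal S$ is not a null set. By Lemma 2.1, the logarithm of the integral to be estimated is at most $\frac{m^2}2x+\Lambda(m)+J$, where
$$
J=\log\int_{\mathcal S}e^{\frac\sigma3T-\alpha_{N,m}+\|u\|_{-s}}\,d\mu_{N,m}.
$$
By (2.7) it suffices to prove that $J\le-\mathcal E_m^2/6+Cn^{5/3}$.

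The set $\mathcal S$ is bounded in $E_N$. So Proposition 2.4 applies with $g=\|u\|_{-s}$ on $\mathcal S$ and $g=-\infty$ elsewhere. Take a maximising control. Then $u\in\mathcal S$ almost surely. Put $\mathcal E=\|\Upsilon\|_{(m)}$ and $\bar{\mathcal E}=(\mathbb E\,\mathcal E^2)^{1/2}$, so that $\bar{\mathcal E}^2\le\mathbb E\int_0^1\|w_t\|_{(m)}^2dt$. We use the three constraints defining $\mathcal S$ in turn.

*Step 1: the constraint $\lambda\le m^2$.* It gives $\sigma\int u\Upsilon^2\le\mathcal E^2$. Since $u=W+\Upsilon$,
$$
\sigma\int W\Upsilon^2+\frac\sigma3\int\Upsilon^3=\frac\sigma3\int u\Upsilon^2+\frac{2\sigma}3\int W\Upsilon^2\le\frac{\mathcal E^2}3+\frac{2\sigma}3\int W\Upsilon^2 .
$$
We have $c_1-c_m\le Cm$, $\|\Upsilon\|_2\le\mathcal E/m$ and $H^1\subset\mathcal C^{-s}$. With (2.4), this yields
$$
|p_0|+\Big|\int\Xi\Upsilon\Big|+(c_1-c_m)\Big|\int u\Big|+\|u\|_{-s}\le C\mathcal M(m+\mathcal E). \tag{2.8}
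$$
Therefore
$$
J\le-\frac{\bar{\mathcal E}^2}6+C\Big(m+\bar{\mathcal E}+\mathbb E\Big|\int W\Upsilon^2\Big|\Big).
$$

*Step 2: the constraint $X\le x$.* By (2.6), it gives $\|\Upsilon\|_2^2\le C\mathcal M(n+m^{-1/2}\mathcal E)$. The first inequality in (2.5) and Hölder's inequality then give
$$
\mathbb E\Big|\int W\Upsilon^2\Big|\le C\big(n^{2/3}\bar{\mathcal E}^{2/3}+m^{-1/3}\bar{\mathcal E}^{4/3}\big).
$$
For any $\eta>0$, Young's inequality bounds each of $\bar{\mathcal E}$, $n^{2/3}\bar{\mathcal E}^{2/3}$ and $m^{-1/3}\bar{\mathcal E}^{4/3}$ by $\eta m^{-4/3}\bar{\mathcal E}^2+C_\eta n^{5/3}$. Hence
$$
J\le-\Big(\frac16-\frac{m^{-4/3}}{12}\Big)\bar{\mathcal E}^2+Cn^{5/3}. \tag{2.9}
$$
This settles the case $m=1$.

*Step 3: the constraint $\lambda>m^2-1$.* It provides $f\in H^1$ with $\|f\|_{(m)}=1$ and $\sigma\int uf^2\ge1-m^{-2}$. By (2.5), $|\sigma\int Wf^2|\le C\mathcal Mm^{-4/3}$. By Hölder's inequality and Proposition 2.2,
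$$
\Big|\sigma\int\Upsilon f^2\Big|\le|\sigma|\,\|\Upsilon\|_3\|f\|_3^2\le(1+Cm^{-2})\frac{\mathcal E}{\mathcal E_m}.
$$
Thus $\mathcal E\ge\mathcal E_m(1-C\mathcal Mm^{-4/3})$ almost surely. Taking expectations gives $\bar{\mathcal E}^2\ge\mathcal E_m^2-Cm^{5/3}$. Inserting this in (2.9) completes the proof. ∎

### 2.4 A matching lower bound

**Proposition 2.6.** *For every $C_1$ there is $C$ such that, for all large $m$ and all $x\in[0,C_1m]$,*
$$
\liminf_{N\to\infty}\log\mathcal Z_N\ge\Psi(m,x)-A(x+Cm^{-1/2})^\gamma-Cm^{5/3}.
$$

*Proof.* Let $\chi$ be smooth, equal to $1$ near the origin and supported in the ball of radius $\ell/8$. Put $\varphi=\sigma^{-1}m^2\chi\,Q(m\,\cdot)$. The decay of $Q$ gives
$$
\|\varphi\|_2^2\asymp m,\qquad \|\varphi\|_{(m)}^2=\mathcal E_m^2+O(1),\qquad \sigma\int\varphi^3=\mathcal E_m^2+O(1).
$$
Use the constant deterministic control $w_t=\Upsilon=\theta_N\pi_N\varphi$, where $\theta_N\ge0$ is chosen so that $\|\Upsilon\|_2^2=x+d_N(m)$. Then $\theta_N\to\theta\le C$ and $\Upsilon\to\theta\varphi$ in $H^1$. In particular $\|\Upsilon\|_{(m)}\le Cm^{3/2}$ for large $N$. By (2.6) and Lemma 2.3, $X(u)=x+\zeta$ with $\|\zeta\|_{L^\gamma}\le Cm^{-1/2}$.

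Apply (2.2), and then Proposition 2.4 with $g=\frac{m^2-1}2X-A|X|^\gamma$. We have
$$
\mathbb E\,g(u)\ge\frac{m^2}2x-Cm^{3/2}-A(x+Cm^{-1/2})^\gamma .
$$
By (2.5) and (2.8), the term $\sigma(c_1-c_m)\int u$ and all terms of $I(\Upsilon)$ except the cubic one have expectation $O(m^{5/3})$. Also $\alpha_N-\alpha_{N,m}\le C\log m$. Finally,
$$
\lim_{N\to\infty}\Big(\frac\sigma3\int\Upsilon^3-\frac12\|\Upsilon\|_{(m)}^2\Big)=\mathcal E_m^2\Big(\frac{\theta^3}3-\frac{\theta^2}2\Big)+O(1)\ge-\frac{\mathcal E_m^2}6-C,
$$
because $\theta^3/3-\theta^2/2$ attains its minimum on $[0,\infty)$ at $\theta=1$. We conclude with (2.7). ∎

### 2.5 Proof of Theorem 1

Let $F(x)=A|x|^\gamma$, and let $\nu_N=\mathcal Z_N\rho_N$ be the unnormalised measure. We use the elementary bound
$$
e^{-F(X)}\le\int_0^\infty\mathbf 1_{\{X\le x\}}F'(x)e^{-F(x)}dx. \tag{2.10}
$$
If $D>0$ and $x>x_0$, then $\Psi(\cdot,x)$ is maximal at $m=(x-x_0)/D$, where it equals $(x-x_0)^3/(6D^2)$. For $\gamma=3$, the outcome is governed by
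$$
\frac{(x-x_0)^3}{6D^2}-Ax^3=\Big(\frac1{6D^2}-A\Big)x^3-\frac{x_0}{2D^2}x^2+O(x),\qquad x\to\infty. \tag{2.11}
$$

*Collapse.* If $D\le0$, take $x=|x_0|+1$ in Proposition 2.6. Then $\Psi(m,x)\ge m^2/2$, and letting $m\to\infty$ shows that $\mathcal Z_N\to\infty$.

If $D>0$ and $\gamma=3$, take $x=x_0+Dm$. The lower bound equals (2.11) up to $O(x^{5/3})$. It tends to $+\infty$ if $6AD^2<1$, or if $6AD^2=1$ and $x_0<0$. So again $\mathcal Z_N\to\infty$.

On the other hand, Theorem 2 and (2.10) give $\sup_N\nu_N(\lambda\le r)<\infty$ for every $r$, since only finitely many values of $m$ are involved. Hence $\rho_N(\lambda\le r)\to0$. By (2.4) with $0<a<b<1$ and Young's inequality, $\lambda$ is bounded above on bounded subsets of $\mathcal C^{-a}$. This proves collapse.

*Normalisability.* Let $D>0$. For $m\ge C_2(1+x)$ with $C_2$ large, the exponent in Theorem 2 is at most $-Dm^3/6$. There are $O((1+x)^2)$ other values of $m$. Summing over the slices and using (2.10), we get
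$$
\int e^{\|u\|_{-s}}d\nu_N\le\int_0^\infty F'(x)\exp\Big(\frac{(x-x_0)_+^3}{6D^2}-F(x)+C(1+x)^{5/3}\Big)dx. \tag{2.12}
$$
The right side does not depend on $N$, and it is finite if $\gamma>3$. By (2.11) it is also finite for $\gamma=3$ if $6AD^2>1$, or if $6AD^2=1$ and $x_0>0$. Proposition 2.6 with one fixed $m$ gives $\liminf\mathcal Z_N>0$. Since $s\in(1/2,2/3)$ is arbitrary, compact embedding shows that $(\rho_N)$ is tight in $\mathcal C^{-s}$.

Let $f$ be bounded and Lipschitz on $\mathcal C^{-s}$. By (2.12), inserting the factor $e^{-\delta\|u\|_{-s}^8}$ changes $\int e^fd\nu_N$ by $O(\delta)$, uniformly in $N$. Replacing $F$ by $\min(F,r)$ afterwards changes the result by at most $C_\delta e^{-r}$, by Proposition 2.5 with $g=0$. The resulting integral converges, by Proposition 2.5 with $g=f-\min(F,r)$.

Letting $r\to\infty$ and then $\delta\to0$, we see that $\int e^fd\nu_N$ converges. The choice $f=0$ gives the convergence of $\mathcal Z_N$. The functions $e^f$ determine measures, so tightness gives the convergence of $\rho_N$. ∎

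## 3 The variational formula and the removal of the cutoff

The shift by $\sigma Z$ below follows Barashkov and Gubinelli [BG20], in the form used for this model in [OOT25]. Proposition 2.5 is a variant of the convergence of the tamed measures in [OOT25].

### 3.1 Proof of Proposition 2.4

We use the following theorem of Föllmer ([Föl85]; see [Leh13]). Let $B$ be a standard Brownian motion in a Euclidean space, and let $\Gamma$ be the law of $B_1$. For every progressively measurable $v$, the law of $B_1+\int_0^1v$ has entropy at most $\frac12\mathbb E\int_0^1|v|^2$ relative to $\Gamma$. Conversely, every law of finite relative entropy arises in this way, with equality, on a suitable filtered space.

Let $H=\frac\sigma3T+g$ and $\Theta=\int_0^1v_t\,dt$. The Gibbs variational principle then gives the Boué–Dupuis formula [BD98] in the form
$$
\log\int e^Hd\mu_{N,m}=\max_v\mathbb E\Big[H(Y+\Theta)-\frac12\int_0^1\|v_t\|_{(m)}^2dt\Big].
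$$
For the maximiser, $Y+\Theta$ has a bounded density with respect to $\mu_{N,m}$. We may therefore restrict to those $v$ for which $\Theta$ has all moments.

With $u=Y+\Theta$,
$$
\frac13T(u)=\frac13\int(Y^3-3c_mY)+\int\mathbb Y_1\Theta+\int\Big(Y\Theta^2+\frac{\Theta^3}3\Big)-(c_1-c_m)\int u .
$$
The first term has mean zero. Since $\mathbb Y$ is a martingale, the second has mean $\mathbb E\int_0^1\langle\dot Z_t,v_t\rangle_{(m)}dt$. Write $v=\sigma\dot Z+w$. Then
$$
\sigma\langle\dot Z_t,v_t\rangle_{(m)}-\frac12\|v_t\|_{(m)}^2=\frac{\sigma^2}2\|\dot Z_t\|_{(m)}^2-\frac12\|w_t\|_{(m)}^2 .
$$
By Wick's formula, $\mathbb E\|\dot Z_t\|_{(m)}^2=2t^2\ell^3\int G_m^3$. So the first term on the right contributes exactly $\alpha_{N,m}$. Finally, $\Theta=\sigma Z+\Upsilon$ gives $\int(Y\Theta^2+\Theta^3/3)=I(\Upsilon)$. ∎

### 3.2 Proof of Proposition 2.5

Here $m=1$, and we show the dependence on $N$. For $\Upsilon\in H^1$ set
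$$
\Phi_N(\Upsilon)=g\Big(W_N+\Upsilon,\ q_{0,N}+2\int W_N\Upsilon+\|\Upsilon\|_2^2\Big)+\sigma I_N(\Upsilon).
$$
By Proposition 2.4,
$$
L_N=\max_w\mathbb E\Big[\Phi_N(\Upsilon)-\delta\|W_N+\Upsilon\|_{-s}^8-\frac12\int_0^1\|w_t\|_{H^1}^2dt\Big].
$$

The $j$-th Littlewood–Paley block of a function $f$ has $L^3$ norm at most
$$
C\min\big(2^{js}\|f\|_{-s},\ 2^{-j(2-s)/3}\|f\|_{H^1}^{2/3}\|f\|_{-s}^{1/3}\big).
$$
Take the geometric mean with weights $1/4$ and $3/4$, and sum over $j$. Since $s<1$, this gives $\|f\|_3^2\le C\|f\|_{H^1}\|f\|_{-s}$. Together with (2.4) and (2.5), we get
$$
|\Phi_N(\Upsilon)|\le C\mathcal M\,(1+\|\Upsilon\|_{H^1})^{3/2}(1+\|\Upsilon\|_{-s})^{3/2}. \tag{3.1}
$$
Note that $\frac32\cdot\frac12+\frac32\cdot\frac18<1$. Young's inequality and comparison with $w=0$ therefore show that $L_N$ is bounded, and that a maximiser satisfies
$$
\mathbb E\Big[\int_0^1\|w_t\|_{H^1}^2dt+\|\Upsilon\|_{-s}^8\Big]\le C. \tag{3.2}
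$$

Let $P_M$ be convolution with the Fejér kernel in $E_M$. It is a contraction of $H^1$ and of $\mathcal C^{-s}$. Given $N,N'\ge M$, take a maximiser $w$ for $L_N$. Adjoin independent Brownian modes if necessary, and use $P_Mw$ as a control for $L_{N'}$. We compare the three terms as $M\to\infty$, uniformly in $N,N'\ge M$.

* The energy of the control does not increase.
* We have $\|W_{N'}+P_M\Upsilon\|_{-s}\le\|W_N+\Upsilon\|_{-s}+\|W_{N'}-P_MW_N\|_{-s}$. The last term tends to $0$ in $L^8$ by Lemma 2.3. So the expected taming term increases by at most $o(1)$.
* By (2.4), $\Phi_N(\Upsilon)$ is Lipschitz on bounded sets as a function of $(W,\Xi,p_0,q_0)$ and of $\Upsilon\in H^{2/3}\cap\mathcal C^{-s}$. The space $H^1$ embeds compactly in this intersection. By Lemma 2.3 and (3.2), $\Phi_N(\Upsilon)-\Phi_{N'}(P_M\Upsilon)$ thus tends to $0$ in probability. By (3.1) and (3.2) it is bounded in $L^p$ for some $p>1$, so it tends to $0$ in $L^1$.

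Hence $L_{N'}\ge L_N-o(1)$. By symmetry, $(L_N)$ is a Cauchy sequence. ∎

## 4 The Hartree interaction

This section proves Theorem 3. For functions on $\mathbb R^3$ let
$$\mathcal D(f)=\iint\frac{f(y)^2f(y')^2}{4\pi|y-y'|}\,dy\,dy'.$$
By Lieb's theorem [Lie77] and scaling, $R$ maximises $\mathcal D(f)/\|f\|_{(1)}^4$. The Pohozaev identities give $\mathcal D(R)=\|R\|_{(1)}^2=\frac43\|R\|_2^2$. Consequently
$$
\mathcal D(f)\le\frac3{4\|R\|_2^2m^3}\|f\|_{(m)}^4,\qquad f\in H^1(\mathbb R^3). \tag{4.1}
$$
The kernel of $(1-\Delta)^{-1}$ on $\mathbb T$ differs from $1/(4\pi|y|)$ by $O(1)$ for $|y|\le\ell/4$. So for $f$ supported in a ball of radius $\ell/8$,
$$
\big|\,\|f^2\|_{H^{-1}}^2-\mathcal D(f)\big|\le C\|f\|_2^4 . \tag{4.2}
$$

### 4.1 Upper bound

Let $\tau=\sqrt{2\sigma}$, and let $\phi$ be an auxiliary field with law $\mu_{2N,1}$. Then
$$
\exp\Big(\frac\sigma4\|u^2-c_1\|_{H^{-1}}^2\Big)=\mathbb E\exp\Big(\frac\tau2\int\phi\,(u^2-c_1)\Big).
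$$
We slice according to the spectrum of the Anderson Hamiltonian with potential $-\tau\phi$. Put
$$\Gamma_m(\phi)=\sup_{\|f\|_{(m)}=1}\tau\int\phi f^2 .$$
Fix a small $\varepsilon>0$ and a large integer $m_0$, on which constants may now depend. Let $B_m$ be the event that $m$ is the least integer $\ge m_0$ with $\Gamma_m\le1-\varepsilon$. By (2.5), these events form a partition, and $\mathbb E\,\Gamma_m\le Cm^{-4/3}$.

*Step 1: the probability of $B_m$.* By Proposition 2.2, $\Gamma_m$ is Lipschitz for the Cameron–Martin norm $\|\cdot\|_{(1)}$, with squared constant at most $3\sigma(1+C/m)/(2\|R\|_2^2m^3)$. For $m>m_0$ we have $B_m\subset\{\Gamma_{m-1}>1-\varepsilon\}$. Gaussian concentration [Led01] therefore gives
$$
\mathbb P(B_m)\le C\exp\Big(-(1-3\varepsilon)\frac{\|R\|_2^2}{3\sigma}m^3\Big). \tag{4.3}
$$

*Step 2: integration over $u$.* Let $K=K_\phi$ be the symmetric operator on $(E_N,\|\cdot\|_{(m)})$ with quadratic form $\tau\int\phi f^2$. On $B_m$ we have $K\le1-\varepsilon$. By Lemma 2.1 and Gaussian integration, for $x\ge0$,
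$$
\int_{X\le x}e^{\frac\tau2\int\phi(u^2-c_1)}d\mu_N\le\exp\Big(\frac{m^2x}2+\Lambda(m)+Cm\Big|\int\phi\Big|-\frac12\operatorname{tr}\big[\log(1-K)+K\big]\Big).
$$
Let $\psi(t)=\min(|t|,|t|^{3/2})$. For $t\le1-\varepsilon$ we have $-\log(1-t)-t\le t^2/2+\psi(t)^2/\varepsilon$. Also
$$\frac14\mathbb E\operatorname{tr}K^2=\frac\sigma4a_{N,m}\le\frac\sigma4a_{N,1}.$$
So on $B_m$,
$$
e^{-\sigma a_{N,1}/4}\int_{X\le x}e^{\frac\tau2\int\phi(u^2-c_1)}d\mu_N\le e^{m^2x/2+\Lambda(m)+S}, \tag{4.4}
$$
where
$$
S=Cm\Big|\int\phi\Big|+\frac14\big(\operatorname{tr}K^2-\mathbb E\operatorname{tr}K^2\big)+\varepsilon^{-1}\|\psi(K)\|_{HS}^2 .
$$

*Step 3: if $m_0$ is large, then $\mathbb E\,e^{S/\varepsilon}\le e^{Cm^2}$ for $m\ge m_0$.* By Hölder's inequality we may treat the three terms of $S$ separately. The first is the modulus of a Gaussian variable of variance $O(m^2)$.

For the second, (2.1) gives
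$$
\operatorname{tr}K^2=\tau^2\iint\phi(y)G_m(y-y')^2\phi(y')\,dy\,dy'=\sum_kb_k|\hat\phi(k)|^2,\qquad 0\le b_k\le C\langle k\rangle_m^{-1}.
$$
This is a sum of squares of independent standard Gaussians, with weights bounded by $C\langle k\rangle_m^{-1}\langle k\rangle_1^{-2}$. The weights are $O(1/m)$ and their squares have bounded sum. After centring, any fixed exponential moment is therefore bounded for large $m$.

For the third, $\psi$ is Lipschitz. By the Hoffman–Wielandt inequality and the bound on $b_k$, the map $\phi\mapsto\|\psi(K_\phi)\|_{HS}$ has Cameron–Martin Lipschitz constant $O(m^{-1/2})$. By Gaussian concentration it is enough to bound its mean, which is at most $\mathbb E\|K\|_{S^3}^{3/2}$, where $S^3$ is the Schatten class.

Let $\phi_j$ be the Littlewood–Paley blocks of $\phi$, and let $a\in(1/2,s)$. The bound on $b_k$ gives $\mathbb E\|K_{\phi_j}\|_{HS}^2\le C$. By (2.5), $\|K_{\phi_j}\|_{op}\le C2^{-j(s-a)}\|\phi\|_{\mathcal C^{-a}}$. Since $\|\cdot\|_{S^3}^{3/2}\le\|\cdot\|_{HS}\|\cdot\|_{op}^{1/2}$, we get $\mathbb E\|K_{\phi_j}\|_{S^3}^{3/2}\le C2^{-j(s-a)/2}$. Minkowski's inequality in $L^{3/2}$ finishes this step.

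*Step 4: summation.* Hölder's inequality gives $\mathbb E[\mathbf 1_{B_m}e^S]\le\mathbb P(B_m)^{1-\varepsilon}e^{Cm^2}$. Put $\widetilde D_\varepsilon=\widetilde D-5\varepsilon\|R\|_2^2/\sigma$, which is positive for small $\varepsilon$. By (2.3), (4.3) and (4.4),
$$
\int_{X\le x}e^{\frac\sigma4(\|u^2-c_1\|_{H^{-1}}^2-a_{N,1})}d\mu_N
\le\sum_{m\ge m_0}e^{\frac{m^2x}2-\frac{\widetilde D_\varepsilon m^3}3}\,e^{-\frac{\varepsilon\|R\|_2^2m^3}{3\sigma}+Cm^2}\le C\exp\Big(\frac{x^3}{6\widetilde D_\varepsilon^2}\Big).
$$
Choose $\varepsilon$ so that $6A\widetilde D_\varepsilon^2>1$, and apply (2.10). This gives $\sup_N\widetilde{\mathcal Z}_N<\infty$.

### 4.2 Lower bound

Fix $a>0$ and let $x=am$. Define $\Upsilon=\theta_N\pi_N\varphi$ as in Proposition 2.6, now with $\varphi=\sigma^{-1/2}m^2\chi R(m\,\cdot)$. Let $u=Y+\Upsilon$, where $Y$ has law $\mu_{N,m}$. As before, $X(u)=x+\zeta$ with $\|\zeta\|_{L^3}\le Cm^{-1/2}$. Orthogonality of the Wiener chaoses gives
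$$
\mathbb E\|u^2-c_1\|_{H^{-1}}^2\ge a_{N,m}+\|\Upsilon^2-(c_1-c_m)\|_{H^{-1}}^2\ge a_{N,1}+\|\Upsilon^2\|_{H^{-1}}^2-Cm^2 .
$$
By (4.2), as $N\to\infty$ and then $m\to\infty$,
$$
\frac\sigma4\|\Upsilon^2\|_{H^{-1}}^2-\frac12\|\Upsilon\|_{(m)}^2=\frac{4\|R\|_2^2m^3}{3\sigma}\Big(\frac{\theta^4}4-\frac{\theta^2}2\Big)+o(m^3)\ge-\frac{\|R\|_2^2m^3}{3\sigma}-o(m^3).
$$
Now (2.2), the Cameron–Martin formula and Jensen's inequality yield
$$
\liminf_{N\to\infty}\log\widetilde{\mathcal Z}_N\ge\Big(\frac a2-\frac{\widetilde D}3-Aa^3-o(1)\Big)m^3 .
$$
If $\widetilde D\le0$, the coefficient is positive for small $a$. If $\widetilde D>0$ and $6A\widetilde D^2<1$, it is positive for $a=\widetilde D$. Letting $m\to\infty$ completes the proof of Theorem 3. ∎

## A Moment bounds

We prove Lemma 2.3. The fields $Y$ and $Z$ are stationary and belong to the first and second Wiener chaos. Wick's formula and (2.1) give
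$$
\mathbb E|\hat Y(k)|^2\le C\langle k\rangle_m^{-2},\qquad \mathbb E|\hat{\mathbb Y}_t(k)|^2\le C\langle k\rangle_m^{-1},\qquad \mathbb E|\hat Z(k)|^2\le C\langle k\rangle_m^{-5}.
$$
By hypercontractivity and Besov embedding (see [MWX17]), all moments of $\|Y\|_{\mathcal C^{-a}}$ for $a>1/2$, and of $\|Z\|_{\mathcal C^b}$ for $b<1$, are bounded uniformly in $N$ and $m$. Multiplication is continuous from $\mathcal C^{-s}\times\mathcal C^{3/4}$ to $\mathcal C^{-s}$. This controls $W$, $\Xi$ and $p_0$.

The same Fourier bounds and hypercontractivity give, in every $L^p$,
$$
\|(m^2-\Delta)^{-1/2}Y\|_2+\Big|\int\mathbb Y_1\Big|=O(m^{-1/2}),\qquad \|Z\|_2=O(m^{-1}),
$$
$$
\|(m^2-\Delta)^{-3/8}Y\|_2+\|(m^2-\Delta)^{3/8}Z\|_2=O(m^{-1/4}).
$$
The second line gives $\int YZ=O(m^{-1/2})$. Since $q_0=\int\mathbb Y_1+\int\Xi$, the bound on $\mathcal M$ follows. The bound on $\int W\varphi$ follows from $\operatorname{Var}\int Y\varphi\le\|\varphi\|_2^2/m^2$ and the bound on $\|Z\|_2$.

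For $m=1$, each Fourier coefficient of $Y$, $\mathbb Y_1$ and $Z$ converges in $L^2$ as $N\to\infty$. The same estimates applied to differences, together with dominated convergence, give the last assertion. ∎

## B Proof of Proposition 2.2

We localise as Gärtner and König [GK00] and [HL23] do for eigenvalues. Take finitely many smooth functions $\chi_j$ with $\sum\chi_j^2=1$, each supported in a ball of radius $\ell/8$. Then
$$
\sum_j\|\chi_jf\|_{(m)}^2=\|f\|_{(m)}^2+\int f^2\sum_j|\nabla\chi_j|^2\le(1+Cm^{-2})\|f\|_{(m)}^2 .
$$
Each $\chi_jf$ can be viewed as a function on $\mathbb R^3$. By (1.1) and the inequality $2m\|\nabla h\|_2\|h\|_2\le\|h\|_{(m)}^2$,
$$
\|f\|_3^2=\|f^2\|_{3/2}\le\sum_j\|\chi_jf\|_3^2\le(2\|Q\|_2^2m^3)^{-1/3}\sum_j\|\chi_jf\|_{(m)}^2 .
$$
Similarly, (4.1) and (4.2) give
$$
\|f^2\|_{H^{-1}}\le\sum_j\|(\chi_jf)^2\|_{H^{-1}}\le\Big(\frac3{4\|R\|_2^2m^3}+\frac C{m^4}\Big)^{1/2}\sum_j\|\chi_jf\|_{(m)}^2 .
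$$
Both claims follow. ∎
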